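# Faster Algorithms for Online Bipartite Matching and Online Rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two online algorithms whose total running time is almost linear. In online bipartite matching, the vertices of one side arrive one by one with their edges, and a maximum matching is required after every arrival. For $n$ vertices and $m$ edges, the best bound so far was $O(m\sqrt n)$. Our first algorithm is deterministic and takes $m^{1+o(1)}$ time. It is a reduction to static maximum flow.

In online rigidity, edges arrive one by one, and after each we must say whether the graph is generically rigid in the plane. The pebble game does this in $O(m+n^2)$ time. Our second algorithm is randomized and takes $O(m)+n^{1+o(1)}$ time. Both bounds are optimal up to the $o(1)$ in the exponent.

## 1 Introduction

Let $G$ be a bipartite graph with $n$ vertices, $m$ edges and no isolated vertex. We call its two sides *clients* and *servers*. If all of $G$ is available, a maximum matching can be found in $m^{1+o(1)}$ time [3, 7].

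In the *online* problem the clients are revealed one at a time, each with its list of neighbours. We must hold a maximum matching of the revealed graph before we see the next client. Earlier clients may be reassigned. One search for an augmenting path per client gives the bound $O(mn)$.

We also study a problem with edge insertions. A simple graph is *rigid* if a generic placement of it in the plane, with bars for edges and joints for vertices, cannot flex. An edge is *redundant* if deleting it adds no degree of freedom. We prove the following.

**Theorem 1.** *A maximum matching can be maintained under any sequence of client arrivals by a deterministic algorithm with total time $m^{1+o(1)}$. Each arrival either leaves the matching unchanged or augments it along one path, which is reported.*

**Theorem 2.** *Let $m$ edges be inserted online into an initially empty simple graph on $n$ vertices. A randomized algorithm maintains the rank of the graph in the planar rigidity matroid, whether it is rigid, and its set of redundant edges. With probability at least $1-1/n$, all answers are correct and the total time is $O(m)+n^{1+o(1)}$.*

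Online matching with reassignments models job scheduling and hashing [1, 5]. Online rigidity is the basic computation in rigidity percolation, where bonds are added to a network one at a time [14, 20].

### 1.1 Previous Results

The matching problem goes back to Grove et al. [13] and Chaudhuri et al. [5]. Bosek, Leniowski, Sankowski and Zych [2] solved it in $O(m\sqrt n)$ total time, equal to the offline bound of Hopcroft and Karp. Bernstein, Holm and Rotenberg [1] proved that shortest augmenting paths make only $O(n\log^2 n)$ reassignments, but this gave no faster algorithm.

The offline time has since become almost linear. To our knowledge, the online bound has remained $O(m\sqrt n)$. The almost-linear algorithms for partially dynamic flow [4, 6] maintain an approximation or detect when one fixed threshold is crossed. Their stated guarantees do not give an exact matching after every arrival. For arbitrary edge insertions, in place of client arrivals, exact matching has polynomial conditional lower bounds [8].

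The standard online method for rigidity is the pebble game [14, 18]. Deák and Madarasi [9] gave an implementation that decides the edges in any prescribed order in $O(m+n^2)$ time. They also showed that independence of one given edge set can be tested offline in almost-linear time [10].

**Our Results.**

- Theorem 1 replaces the factor $\sqrt n$ in [2] by $n^{o(1)}$. More precisely, the online problem costs at most a factor $2^{O(\sqrt{\log m\log\log m})}$ more than static maximum flow on $O(m)$ arcs.
- Theorem 2 replaces the term $n^2$ in [9] by $n^{1+o(1)}$. Unlike the pebble game, our algorithm does not list the maximal rigid subgraphs.

Our algorithms bear some resemblance to the work of Kavitha and Mathew [16] on online topological ordering, which builds on Katriel and Bodlaender [15]. They handle an insertion by searching from two sides, keeping the two sides in balance, and rearranging only what was visited. They pay for the searches by showing that an expensive insertion makes much irreversible progress.

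Our search for augmenting paths also has two sides. The backward side consists of trees hanging from free servers, and the forward side starts at the new client. The two sides advance through the same scales: at scale $i$, the forward search may meet only backward trees of size $O(2^i)$. In [16], progress is the number of newly comparable pairs. Here it is the loss of surplus in Hall's condition, which lets only a $2^{-i}$ fraction of the arrivals use a tree of scale $i$. For rigidity we likewise alternate a search for dependence with a test for independence, and charge the work to whichever succeeds.

Several ingredients are borrowed.

- Our layers are a coarse form of the decomposition in [1, 12]. Lemma 5 is modelled on the bound in [1] for the number of long augmenting paths.
- Lemma 3 adds a size bound to a theorem of Lovász [19] on graphs of positive surplus.
- Rebuilding periodically and recursing on the disturbed part resembles expander pruning [21].
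- Section 4 uses the local cut search of Forster et al. [11], and condenses rigid parts into bodies as Moukarzel [20] does.

**Organization of the paper.** Section 2 describes the matching algorithm and proves it correct. Section 3 bounds its running time. Section 4 treats rigidity.

## 2 The $m^{1+o(1)}$ Algorithm

A client is *accepted* if it and all previously accepted clients can be matched simultaneously. Otherwise it is *rejected*. The matchable sets of clients form a matroid, so any matching that covers the accepted clients is maximum. A *matcher* is an online algorithm that accepts or rejects each client, keeps such a matching, and reports every change to it.

For a set $A$ of clients, let $\Gamma(A)$ be its set of neighbours and let $\sigma(A)=|\Gamma(A)|-|A|$ be its *surplus*. Every set of accepted clients has nonnegative surplus.

We use two published tools. A maximum flow and a minimum cut in a network with $a$ arcs and integer capacities at most $U$ can be found deterministically in $a^{1+o(1)}\log U$ time [3]. Dynamic trees support links, cuts, path additions and path minima in logarithmic amortized time [22].

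We begin with two simplifications. Call a matcher *steerable* if it has these properties:

- An ordinary arrival changes its matching only if the client is accepted, and then only along one augmenting path from that client.
- The caller may instead *seat* a new client at a specified free neighbour, and then nothing else changes.

**Lemma 1.** *Any matcher can be made steerable at the cost of a constant factor in total time.*

*Proof.* Pass every client to the given matcher, and let $M'$ be its matching. Keep a second matching $M$ that covers the same clients. A seated client is necessarily accepted, and in $M$ we give it the specified server.

When an ordinary client $c$ is accepted, it is the only client covered by $M'$ and not by $M$. Its component in $M\triangle M'$ is therefore a path ending at a server that is free in $M$. Augment $M$ along this path. Each client on the path had different partners in $M$ and $M'$, and now has the same partner. Disagreements arise only from seatings and from reported changes to $M'$, so these pay for all the paths. ∎

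**Lemma 2.** *It suffices to construct a matcher for $m$ clients of degree at most 3 with total time $m^{1+o(1)}$.*

*Proof.* Replace a client $c$ with neighbours $s_1,\dots,s_d$ by copies $c_1,\dots,c_d$, and create new servers $p_1,\dots,p_{d-1}$. Join $c_j$ to $s_j$ and to those of $p_{j-1},p_j$ that exist. The first $d-1$ copies are always accepted, since $c_j$ can take $p_j$.

If all $d$ copies are matched, one of them holds an original server. Conversely, if one copy holds its original server, the others can be matched to $p_1,\dots,p_{d-1}$. By induction on arrivals, $c_d$ is accepted exactly when $c$ is. Keep a list of the copies of $c$ that hold original servers, and give $c$ the server of the first. Lemma 1 then supplies the augmenting paths of Theorem 1. ∎

Fix integers $K\ge2$ and $H\ge 1$, to be chosen later. Let $\ell$ be the least integer with $2^\ell>K^H$. For $h=0,\dots,H$ we construct a steerable matcher *of order $h$*, which handles up to $K^h$ clients of degree at most 3. Order 0 is trivial. A matcher of order $h\ge1$ works in phases, and each phase begins with the following computation.

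### 2.1 Layers and backward trees

Let $C$ be the set of clients accepted so far. For $1\le i\le\ell$ define
$$f_i(A)=\frac{|A|}{2^i}-\sigma(A),$$
and let $A_i$ maximize $f_i$ over the subsets of $C$. Put $A_0=C$.

These sets are nested. The function $f_i$ is supermodular, so $A_{i+1}\not\subseteq A_i$ would give
$$f_i(A_i\cup A_{i+1})-f_i(A_i)\ \ge\ f_i(A_{i+1})-f_i(A_i\cap A_{i+1})\ >\ f_{i+1}(A_{i+1})-f_{i+1}(A_i\cap A_{i+1})\ \ge\ 0,$$
contrary to the choice of $A_i$.

The *layer* of a client is the largest $i$ such that $A_i$ contains it. The layer of a server is the largest $i$ such that $\Gamma(A_i)$ contains it, or 0 if there is no such $i$. Thus no client has a neighbour in a lower layer.

**Lemma 3.** *Using $O(\ell)$ maximum flows on $O(|C|)$ arcs and $O(\ell|C|)$ further time, we can compute the layers and a matching $M$ covering $C$ such that:*

*(a) Every client is matched within its layer, and layer $\ell$ has no free server.*

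*(b) Each layer $i<\ell$ is partitioned into trees with at most $5\cdot2^i$ clients each. A tree has exactly one free server, its root. From any other server of the tree, the tree path to the root is alternating and starts with a matching edge.*

*Proof.* Give the arcs from the source to the clients capacity $2^i+1$, the edges unbounded capacity, and the arcs from the servers to the sink capacity $2^i$. The cut with source side $A\cup\Gamma(A)$ has capacity $(2^i+1)|C|-2^if_i(A)$. Hence a minimum cut yields $A_i$.

Since $f_\ell(A_\ell)\ge0$ and $|A_\ell|<2^\ell$, we have $\sigma(A_\ell)=0$. So layer $\ell$ has a perfect matching.

Now let $i<\ell$ and $L=2^{i+1}$. For any set $B$ of clients of layer $i$, the inequality $f_{i+1}(A_{i+1}\cup B)\le f_{i+1}(A_{i+1})$ says that
$$|\Gamma(B)\setminus\Gamma(A_{i+1})|\ \ge\ (1+1/L)\,|B|.$$
The servers counted on the left lie in layer $i$. Hence layer $i$ carries a flow in which every client sends $L+1$ units and every server receives at most $L$.

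We make the support of this flow a forest in the usual way. Insert its edges one by one into dynamic trees. Whenever a cycle closes, shift flow around it until some edge carries none, and delete that edge. At the end, discard all edges without flow.

Root each tree of the support at a server. A client sends more than $L$ units, so it has a parent and one or two children. Delete the parent edge of every client with two children. Every client now has degree exactly 2. The resulting components are our trees.

To bound their size, take a server $s$, and let $B$ be the set of clients below $s$ in its component. Each has one child and has lost no edge. All their flow therefore goes to $s$ and to their $|B|$ children. Thus $(L+1)|B|\le L(|B|+1)$, that is, $|B|\le L$. The top vertex of a component is a server or a client with two children. So a component has at most $2L+1\le5\cdot2^i$ clients.

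Finally, root each component afresh at any one of its servers, and match each client to its only child. ∎

A server adjacent to no client of $C$, including one we have not yet seen, is a one-vertex tree of layer 0. In particular, the first phase needs no computation.

Any one server of a tree can be *vacated* by moving each client on its path one server towards the root. Doing this uses up the tree. The task of the forward search is to cross the used trees and reach one that is still intact. We delegate this task to matchers of lower order.

### 2.2 Our algorithm for inserting a new client

At the start of a phase all trees are *intact*. A client is *active* if it was accepted in this phase or belongs to a *used* tree. The *load* of the phase is the number of its arrivals plus the number of clients in its used trees.

Each layer $i<\ell$ has a steerable matcher $F_i$ of order $h-1$. It is created when first needed and discarded at the end of the phase. It sees only active and arriving clients, so it regards every server of an intact tree as free. A client is always given to $F_i$ with just those neighbours that are then in layer $i$. A seated client is always seated at its partner in $M$.

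**Algorithm 1: inserting a client $c$.**

1. Increase the load by 1.
2. For $i=0,1,\dots,\ell-1$, offer $c$ to $F_i$.
   - **If $F_i$ accepts $c$**, along a path $P$ ending at a server $s$:
     - Let $T$ be the tree containing $s$. Vacate $s$ and augment $M$ along $P$.
     - Put $c$ in layer $i$. Declare $T$ used and add its number of clients to the load.
     - If the load is less than $K^{h-1}$, seat the clients of $T$ in $F_i$.
     - Accept $c$ and go to step 4.
   - **If $F_i$ rejects $c$:**
     - Find all servers reachable from $c$ by alternating paths inside layer $i$.
     - *Promote* these servers and their partners to layer $i+1$.
     - If $i+1<\ell$, seat the promoted clients in $F_{i+1}$.
3. Reject $c$.
4. If the load is at least $K^{h-1}$, start a new phase.

We make this matcher steerable by Lemma 1. Layers never decrease within a phase, so each client is given to $F_i$ at most once. The tests on the load therefore ensure that $F_i$ receives at most $K^{h-1}$ clients.

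### 2.3 Correctness

**Lemma 4.** *Algorithm 1 accepts and rejects correctly. It preserves (I1) and (I2) below, and it preserves (I3) unless the phase ends.*

- **(I1)** *$M$ covers exactly the accepted clients. Each is matched within its layer and has no neighbour in a lower layer. Layer $\ell$ has no free server.*
- **(I2)** *An intact tree has its original layer and matching. Every server of a used tree is held by an active client.*
- **(I3)** *The clients accepted by $F_i$ are the active clients of layer $i$ and the set $Z_i$ of clients promoted out of layer $i$. For an active client of layer $i$, $F_i$ knows all its neighbours now in layer $i$ and gives it the same partner as $M$. Within $F_i$, the neighbours of $Z_i$ are exactly the $|Z_i|$ servers promoted out of layer $i$.*

*Proof.* Lemma 3 gives the invariants at the start of a phase. Assume that they hold when $c$ is offered to $F_i$, and that $c$ has no neighbour below layer $i$. By (I3), a server of layer $i$ is free in $F_i$ exactly when no active client holds it.

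*Suppose $F_i$ accepts.* Within $F_i$, the servers promoted out of layer $i$ are all held by $Z_i$, and an alternating path that enters them cannot leave. So $P$ stays in layer $i$ and alternates with respect to $M$.

No active client holds $s$. By (I2), $T$ is intact and lies in layer $i$. The other servers of $P$ are held by active clients, so $P$ meets $T$ only in $s$. We may therefore vacate $s$ and augment along $P$. Afterwards every server of $T$ is held by an active client. The clients of $T$ hold the servers of $T$ other than $s$. These are free in $F_i$, so the seatings are legal. All the invariants are preserved.

*Suppose $F_i$ rejects.* Every server reached by the search is held by an active client, since the first exception would end an augmenting path in $F_i$. Thus only active clients are promoted, and no intact tree is touched.

Equally many clients and servers are promoted, and every layer-$i$ neighbour of a promoted client is promoted too. This preserves (I1), and (I3) for $F_i$. The promoted servers are new to $F_{i+1}$, so the seatings are legal. By (I1), no client that was already in layer $i+1$ is adjacent to them. So (I3) also holds for $F_{i+1}$. Moreover, $c$ now has no neighbour below layer $i+1$.

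If step 3 is reached, all neighbours of $c$ are in layer $\ell$. That layer has as many clients as servers, and its clients have no neighbours outside it. Together with $c$ they violate Hall's condition, so rejection is correct. ∎

## 3 Running Time Analysis

Consider a matcher of order $h\ge1$ that receives $r\le K^h$ clients. Its work consists of three tasks:

1. computing the layers and trees at the start of each phase;
2. promoting vertices, vacating servers, and handing clients to the matchers $F_i$;
3. running the matchers $F_i$ and copying their paths.

All three are controlled by the following lemma, proved in Section 3.1.

**Lemma 5.** *For $0\le i<\ell$, at most $r/2^i$ trees of layer $i$ are used over all phases together.*

By Lemmas 3 and 5, the loads of all phases sum to at most
$$r+\sum_{i<\ell}\frac r{2^i}\cdot5\cdot2^i\ \le\ 6\ell r.\tag{1}$$

Let $\mu\ge\ell$ bound the time per arc of maximum flow on networks with $O(K^H)$ arcs and capacities polynomial in $K^H$. Let $t_h$ be the worst-case amortized time per client of a matcher of order $h$.

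**Lemma 6.** *There is an absolute constant $\gamma\ge 1$ such that $t_h\le\gamma\ell^2(K\mu+t_{h-1})$.*

*Proof.* A completed phase has load at least $K^{h-1}$. By (1), there are at most $6\ell K$ completed phases. Each rebuild takes $O(\ell\mu r)$ time, so task 1 costs $O(\ell^2K\mu r)$.

Within a phase, a client counted in the load is handed to at most $\ell$ matchers and promoted at most $\ell$ times. By (1), there are $O(\ell^2r)$ such events. Each costs $O(\ell)$ time, which includes a search-tree lookup to rename its servers for $F_i$. A search after a rejection takes time proportional to one plus the number of clients it promotes. Vacating a server is linear in the size of its tree. So task 2 costs $O(\ell^3r)$.

The matchers $F_i$ receive at most $6\ell^2r$ clients in total, so task 3 costs $O(\ell^2r\,t_{h-1})$. Lemma 1 adds a constant factor. ∎

Since $t_0=O(1)$, we get $t_H=O\big((2\gamma\ell^2)^HK\mu\big)$. For large $m$, choose
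$$H=\left\lceil\sqrt{\log m/\log\log m}\,\right\rceil,\qquad K=\lceil m^{1/H}\rceil.$$
Then $m\le K^H=O(m)$ and $\ell=O(\log m)$. The total time is
$$m\,\mu\cdot2^{O(\sqrt{\log m\log\log m})},$$
and $\mu=m^{o(1)}$ by [3].

If $m$ is not known, keep an estimate. Whenever it is exceeded, double it and replay the input. The outermost use of Lemma 1 hides these restarts. Theorem 1 now follows from Lemmas 2, 4 and 6.

### 3.1 Proof of Lemma 5

An accepted client uses one tree and a rejected client uses none. This settles $i=0$.

Let $i\ge1$, and let $\Phi_i$ be the maximum of $f_i(A)$ over all sets $A$ of accepted clients. Initially $\Phi_i=0$. Surpluses are nonnegative, so always $\Phi_i\le r/2^i$. It suffices to show that a phase which uses $k$ trees of layers $\ge i$ increases $\Phi_i$ by at least $k$.

Consider the number of servers minus the number of clients in layers $\ge i$. At the start of the phase this difference is $\sigma(A_i)$, and $\Phi_i=f_i(A_i)$. A promotion moves equally many clients and servers, so it leaves the difference unchanged. A client accepted in a layer $\ge i$ lowers it by one. At the end of the phase the difference is therefore $\sigma(A_i)-k$.

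Let $A'$ be the set of clients then in layers $\ge i$. Layers do not decrease, so $A'\supseteq A_i$. By (I1), all neighbours of $A'$ are in layers $\ge i$, so $\sigma(A')\le\sigma(A_i)-k$. Hence $f_i(A')\ge f_i(A_i)+k$. ∎

## 4 The $O(m)+n^{1+o(1)}$ Algorithm for Rigidity

Let $V$ be the vertex set. For an edge set $I$ and $X\subseteq V$, let $I(X)$ be the set of edges of $I$ with both ends in $X$. Call $I$ *sparse* if $|I(X)|\le2|X|-3$ whenever $|X|\ge2$. Call such an $X$ *tight* if equality holds. By the theorem of Pollaczek-Geiringer and Laman [17], the sparse sets are the independent sets of the planar rigidity matroid, and a graph is rigid exactly when its rank is $2n-3$.

We maintain the greedy basis $I$. A new edge $uv$ is *dependent* if some tight set contains $u$ and $v$. Otherwise it is *independent* and joins $I$.

Since $|I(X)|$ is supermodular, two tight sets that share at least two vertices have a tight intersection. So for a dependent edge $uv$ there is a smallest tight set $Y_{uv}$ containing its ends. Its fundamental circuit is $I(Y_{uv})+uv$. The redundant edges are those lying in a circuit, that is, the dependent edges and the edges of the sets $I(Y_{uv})$.

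**Testing for independence.** Let $J=\lceil\log_2n\rceil$. We run matchers $\mathcal M_0,\dots,\mathcal M_J$ from Theorem 1. For $j<J$, each vertex is *$j$-marked* independently with probability
$$p_j=\min\{1,\ 100\cdot2^{-j}\ln n\}.$$
No vertex is $J$-marked. In $\mathcal M_j$, a $j$-marked vertex has one server and any other vertex has two. The clients are edges, each adjacent to the servers of its two ends.

Every edge of $I$ will have been offered to every $\mathcal M_j$, and only edges of $I$ will be accepted. By Hall's theorem, $\mathcal M_J$ accepts all of $I$.

**Lemma 7.** *(a) The number of edges of $I$ rejected by $\mathcal M_j$ is at most the number of $j$-marked vertices.*

*(b) If $uv$ is dependent and $Y_{uv}$ contains at least three $j$-marked vertices, then $\mathcal M_j$ rejects $uv$.*

*Proof.* (a) Take a matching of $I$ with two servers per vertex, and delete one server at each marked vertex. The matching of $\mathcal M_j$ is at least as large as what remains.

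(b) Put $Y=Y_{uv}$. For $X\subseteq Y$, the number of edges of $I(Y)$ meeting $X$ is $2|Y|-3-|I(Y\setminus X)|$. There are three cases.

- If $|Y\setminus X|\ge2$, this is at least $2|X|$.
- If $|Y\setminus X|=1$, it is $2|X|-1$, and $X$ contains a marked vertex.
- If $X=Y$, it is $2|X|-3$, and $X$ contains three marked vertices.

In each case it is at least the number of servers of $X$. By Hall's theorem, edges of $I(Y)$ can occupy all servers of $Y$. So $I(Y)$ spans $uv$ in the matroid of matchable sets. The clients accepted by $\mathcal M_j$ span $I$, and hence they span $uv$. ∎

**Searching for dependence.** We keep $I$ partitioned into *bodies*. Each body $B$ equals $I(V_B)$ for a tight set $V_B$. A new edge of $I$ is a body by itself.

Define a digraph $D$ whose nodes are the vertices, the bodies and a sink $g$. A vertex has one outgoing arc for each of its two servers in $\mathcal M_J$. The arc goes to the body of the edge holding that server, or to $g$ if the server is free. If $x\in V_B$ has $t$ arcs to $B$, then $B$ has $2-t$ arcs to $x$. Thus $B$ has out-degree $2|V_B|-|B|=3$.

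We can test in constant time whether $u$ and $v$ lie in a common body $B$. Four arcs would join $B$ to $\{u,v\}$, so one of them would leave $u$ or $v$. This leaves at most four candidates for $B$.

Suppose there is no common body. A *cut* is a node set $S=X\cup\mathcal A$, where $u,v\in X\subseteq V$ and $\mathcal A$ is a set of bodies. The number of arcs leaving it is
$$d(S)=2|X|+\sum_{B\in\mathcal A}\big(3-2|X\cap V_B|\big).\tag{2}$$

**Lemma 8.** *(a) Every cut has $d(S)\ge3$. If $d(S)=3$, the union of its bodies is $I(W)$ for a tight set $W$ containing $u$ and $v$.*

*(b) Let $uv$ be dependent, and let $\mathcal A_0$ consist of the $q$ bodies having an edge in $I(Y_{uv})$. Then $2\le q<2|Y_{uv}|$. Some cut $S_0$ with body set $\mathcal A_0$ has $d(S_0)=3$ and contains the tails of at most $7q$ arcs.*

*Proof.* (a) Let $\mathcal A'$ consist of the bodies in $\mathcal A$ with $|X\cap V_B|\ge2$. The other bodies contribute positive terms to (2). Put $W=X\cup\bigcup_{B\in\mathcal A'}V_B$. Bodies are disjoint edge sets, so
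$$3\ \le\ 2|W|-|I(W)|\ \le\ 2|X|+\sum_{B\in\mathcal A'}\big(2|V_B\setminus X|-|B|\big)\ \le\ d(S).$$
If $d(S)=3$, equality holds throughout. Then $\mathcal A'=\mathcal A$, the set $W$ is tight, and $I(W)$ has no edge outside these bodies.

(b) Put $Y=Y_{uv}$. A tight set has no isolated vertex, so the sets $V_B$ with $B\in\mathcal A_0$ cover $Y$. No body contains both $u$ and $v$, so $2\le q\le|I(Y)|<2|Y|$.

Each $Y\cap V_B$ is tight, and the edge sets $I(Y\cap V_B)$ partition $I(Y)$. Hence
$$\sum_{B\in\mathcal A_0}\big(2|Y\cap V_B|-3\big)=2|Y|-3.$$
This gives $d(Y\cup\mathcal A_0)=3$. It also shows that at most $3(q-1)/2$ vertices of $Y$ lie in two or more of these bodies. Remove all other vertices except $u$ and $v$. By (2), this does not change $d$. The remaining nodes have total out-degree at most $3(q-1)+4+3q\le7q$. ∎

We look for such a cut by the method of [11]. A *probe with budget $L$* performs the following step three times.

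> Search breadth-first from $\{u,v\}$ until $g$ is reached or $L$ arcs have been scanned. In the first case let $z=g$. Otherwise let $z$ be the tail of a uniformly random scanned arc. Reverse the search path from $\{u,v\}$ to $z$.

A reversal lowers the number of arcs leaving a cut by one if $z$ is outside the cut, and otherwise leaves it unchanged. By Lemma 8(a), none of the three searches runs out of arcs.

The probe then searches a fourth time. It *succeeds* if this search runs out of arcs within the budget without reaching $g$, and it returns the set $S$ reached. All reversals are then undone. A probe takes $O(L)$ time.

**Lemma 9.** *If a probe succeeds, then $uv$ is dependent and the bodies in $S$ are exactly $\mathcal A_0$. If $uv$ is dependent and $L\ge42q$, a probe succeeds with probability at least $1/2$.*

*Proof.* On success, three reversals have removed every arc leaving $S$. So $d(S)=3$, and all three nodes $z$ lie outside $S$. By Lemma 8(a), $uv$ is dependent. Since $W\supseteq Y_{uv}$, the cut $S$ contains $\mathcal A_0$.

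The function $d$ is submodular, and both $S\cap S_0$ and $S\cup S_0$ are cuts. So $d(S\cap S_0)=3$. The reversals therefore remove every arc leaving $S\cap S_0$ as well, which forces $S\subseteq S_0$.

For the second claim, a reversal never increases the number of arcs with tail in $S_0$. Each $z$ thus lies in $S_0$ with probability at most $7q/L\le1/6$. With probability at least $1/2$ none does, and then the fourth search cannot leave $S_0$. ∎

### 4.1 The algorithm

The search and the test take turns, one scale at a time.

**Algorithm 2: inserting an edge $uv$.**

1. If $u$ and $v$ lie in a common body, declare $uv$ dependent and stop.
2. For $j=0,1,\dots,J$:
   - Run $\lceil5\log_2n\rceil$ probes with budget $84\cdot2^j$. If one succeeds, merge the bodies it returns, declare $uv$ dependent and stop.
   - Offer $uv$ to $\mathcal M_j$. If it is accepted, add it to $I$ as a new body, offer it to $\mathcal M_{j+1},\dots,\mathcal M_J$, and stop.

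By Lemma 8(a), a merge produces a valid body.

Fix the input sequence. It determines the greedy basis and all the sets $Y_{uv}$. Consider three events.

- **(E1)** For every dependent $uv$ and every $j<J$ with $|Y_{uv}|>2^j$, the set $Y_{uv}$ has at least three $j$-marked vertices.
- **(E2)** For every $j<J$, at most $2np_j$ vertices are $j$-marked.
- **(E3)** Whenever a dependent edge reaches a stage $j$ with $2^{j+1}\ge q$, one of the probes at that stage succeeds.

If $p_j=1$, then (E1) and (E2) hold for $j$ with certainty, since $|Y_{uv}|\ge3$ in a simple graph. Otherwise the relevant means exceed $100\ln n$, and by Chernoff bounds each condition fails with probability at most $n^{-12}$. As long as no error has occurred, Lemma 9 shows that (E3) fails for a given edge with probability at most $n^{-5}$. By a union bound, all three events hold with probability at least $1-1/n$. Assume that they do.

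We argue by induction on insertions. For a dependent edge that passes step 1, let $j^*$ be the first stage with $2^{j^*+1}\ge q$. Since $q<2n$, we have $j^*\le J$. At any earlier stage $|Y_{uv}|>q/2>2^j$, so $\mathcal M_j$ rejects the edge by Lemma 7(b). A probe therefore succeeds by stage $j^*$, and no matcher accepts the edge.

For an independent edge, no probe succeeds, and some matcher accepts it by stage $J$. Thus $I$ is the greedy basis, and the graph is rigid exactly when $|I|=2n-3$.

By Lemma 9, a merge joins exactly the bodies that meet $I(Y_{uv})$. If step 1 applies, $I(Y_{uv})$ already lies in one body with more than one edge. Hence the redundant edges of $I$ are exactly those in bodies with more than one edge.

### 4.2 The running time

**Lemma 10.** *Under (E1)–(E3), each matcher receives at most $4n$ clients, and all probes together take $O(n\log^3n)$ time.*

*Proof.* We divide the edges that enter step 2 according to how that step ends.

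Suppose a probe succeeds. The edge has spent $O(q\log n)$ time on probes, and the number of bodies drops by $q-1\ge q/2$. Fewer than $2n$ one-edge bodies are ever created. So there are fewer than $2n$ such edges, and their probes cost $O(n\log n)$ in total.

Suppose instead that a matcher accepts. Then the edge joins $I$, which happens fewer than $2n$ times. Stage 0 costs $O(n\log n)$ over these edges. Such an edge reaches stage $j+1$ only if $\mathcal M_j$ rejects it. By Lemma 7(a) and (E2), this happens for $O(2^{-j}n\log n)$ edges, and each spends $O(2^j\log n)$ time at that stage. Summing over $j$ gives $O(n\log^3n)$. ∎

By Theorem 1, the $J+1$ matchers take $n^{1+o(1)}$ time together. Step 1 takes $O(m)$ time. It remains to maintain $D$.

Each edge stores its body, and each body stores the heads of its three arcs. We apply an augmenting path of $\mathcal M_J$ from its free end. When an edge of $B$ moves from a server of $x$ to a server of $y$, one head $y$ of $B$ is replaced by $x$. This takes constant time per step.

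In a merge we relabel the edges of all bodies but the largest, at a total cost of $O(n\log n)$. The heads of the new body are among the $3q$ old heads, so we find them in $O(q)$ time. This proves Theorem 2.

**Conclusions.** Exact bipartite matching under client arrivals and planar rigidity under edge insertions can both be maintained in almost-linear total time. Our matching algorithm bounds its reassignments only by its running time. We do not know whether the $O(n\log^2n)$ reassignments of [1] can be achieved at the same speed, or whether Theorem 2 can be made deterministic.
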